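# BCS Theory Is Exact for the Many-Electron System with Delta-Interaction at Large Fermi Energy

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study spin-½ electrons in $d\ge2$ dimensions with the full attractive delta interaction in a shell of half-width $\omega_D$ around the Fermi surface. We prove that BCS theory becomes exact as $E_F/\omega_D\to\infty$, for every dimensionless coupling and in particular below the BCS temperature. The errors are powers of $\omega_D/E_F$, uniformly in volume and temperature. At zero field the free energy is given by the global minimum of the effective potential. In a symmetry breaking field which vanishes in the limit, the propagators are those of BCS theory and the fluctuations are those of the random phase approximation, including the Goldstone pole.

## I. Introduction and Results

At inverse temperature $\beta$ and in the volume $[0,L]^d$, the many-electron system with attractive delta interaction has the normalized partition function

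$$Z=\int e^{-V(\{\phi_q\})}\prod_q\frac{d\phi_qd\bar\phi_q}{\pi},\qquad V=\sum_q|\phi_q|^2-\log\det\Big[Id+\frac\lambda\kappa\,\bar C\phi C\phi^*\Big].\tag1$$

Here $\kappa=\beta L^d$, $\lambda>0$ and $\phi=(\phi_{k-p})_{k,p}$. The matrix $C$ is diagonal with entries $1/a_k$, where $a_k=ik_0-e_{\bf k}$. The momenta run over

$$M=\Big\{(k_0,{\bf k})\in\tfrac\pi\beta(2\mathbb Z+1)\times\big(\tfrac{2\pi}L\mathbb Z\big)^d\;:\;|e_{\bf k}|\le1,\ |k_0|\le\nu\Big\}\tag2$$

with a fixed cutoff $\nu$ and $\beta\ge\pi/\nu$. Lehmann [1] showed that ${\rm Re}\,V$ is minimal at the BCS configuration, with the value

$$V_{\min}=\min_{\Phi\ge0}V_{\rm BCS}(\Phi),\qquad V_{\rm BCS}(\Phi)=\frac{\kappa\Phi^2}\lambda-\sum_{k\in M}\log\Big(1+\frac{\Phi^2}{|a_k|^2}\Big).\tag3$$

He also computed the quadratic form of $V$ at the minimum, and pointed out that the resulting Gaussian approximation is not controlled. The integrand in (1) is complex, and the location of its largest modulus does not determine the integral. So the question remains whether the BCS configuration governs the model.

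We show that it does in the regime for which BCS theory was designed [2], where the Fermi energy $E_F$ is much larger than the half-width $\omega_D$ of the shell. In units with $\omega_D=1$ and Fermi velocity $1$, we take $d\ge2$ and

$$e_{\bf k}=\frac{{\bf k}^2-k_F^2}{2k_F},\qquad N_0=\frac{|S^{d-1}|}{(2\pi)^d}k_F^{d-1},\qquad\lambda=\frac g{N_0}.\tag4$$

Thus $k_F=2E_F/\omega_D$, and $N_0$ is the density of states. The dimensionless coupling $g>0$ is arbitrary and fixed. No term of the interaction is dropped, and $L$ may be taken to infinity before $k_F$.

To include a symmetry breaking field $h$, we use the Grassmann form of the model. Put $\Psi_k=(\bar\psi_{-k\downarrow},\psi_{k\uparrow})$ and $\bar\Psi_k=(\bar\psi_{k\uparrow},-\psi_{-k\downarrow})$. For a matrix $A$ on $\mathbb C^M\oplus\mathbb C^M$ let

$$f(A)=\int e^{\bar\Psi A\Psi+\lambda\int n_\uparrow(z)n_\downarrow(z)\,dz}\,d\bar\Psi d\Psi,\qquad A_h(k)=\begin{pmatrix}h&a_k\\ \bar a_k&-h\end{pmatrix}.\tag5$$

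Here $z\in[0,\beta]\times[0,L]^d$, $n_\sigma(z)=\bar\psi_\sigma(z)\psi_\sigma(z)$ and $\psi_\sigma(z)=\kappa^{-1/2}\sum_ke^{ikz}\psi_{k\sigma}$. The normalization is $f=\det$ for $\lambda=0$. The partition function in the field $h$ is $Z_h=f(A_h)/\det A_0$, and $Z_0=Z$ by the Hubbard–Stratonovich transformation [1].

Define $\Gamma(A)$ by $d\log f={\rm tr}(\Gamma\,dA)$. At $A=A_h$ it is diagonal in $k$, and the $2\times2$ matrix $\Gamma(k)$ consists of the normal and anomalous two-point functions. The pair amplitude is $m=(2\kappa)^{-1}\partial_h\log Z_h$.

The BCS quantities are as follows. Set

$$I[F]=\frac1\beta\sum_{|k_0|\le\nu}\int_{-1}^1F(k_0,e)\,de,\qquad b(\Phi)=I\Big[\frac1{k_0^2+e^2+\Phi^2}\Big].$$

For $h>0$ let $\Delta_h$ be the unique positive solution of the gap equation, and let $\Gamma^0$ be the BCS propagator:

$$\frac h{\Delta_h}+g\,b(\Delta_h)=1,\qquad\Gamma^0(k)=A_{\Delta_h}(k)^{-1}.\tag6$$

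As $h\downarrow0$, $\Delta_h$ decreases to the BCS gap $\Delta$. It is positive exactly when $g\,b(0)>1$, which holds at low temperature for every $g>0$.

Our results hold for large $k_F$ and all $L\ge L_0(k_F)$, with constants independent of $\beta$, $L$ and $k_F$. Theorem 1 states that for $k_F^{-1/400}\le h\le1$

$$\max_k\|\Gamma(k)-\Gamma^0(k)\|\le Ck_F^{-1/20},\qquad|\lambda m-(\Delta_h-h)|\le Ck_F^{-1/20}.\tag7$$

Below the BCS temperature, a field which vanishes as $k_F\to\infty$ therefore produces the full order parameter and the gapped propagator. Theorem 2 concerns the integral (1) itself, at zero field:

$$0\le\log Z+V_{\min}\le C\kappa N_0\,k_F^{-1/400}.\tag8$$

Below the BCS temperature $V_{\min}$ is of order $\kappa N_0$, so (8) determines the free energy. The lower bound is an exact inequality for all values of the parameters. In Section III we show that all connected four-point functions are given by Anderson's random phase approximation [3] (Theorem 3). For static phase fluctuations this yields a Goldstone pole containing the coefficient $\alpha_q$ of [1].

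Feldman, Magnen, Rivasseau and Trubowitz [4] proposed that the size of the Fermi surface should act as an intrinsic large $N$ parameter. Our theorems establish the leading order of this picture non-perturbatively. Exactness of BCS theory was known for the reduced interaction [5], for related truncations [6], and in the Kac limit of infinite interaction range [7]. For the local interaction, the constructive results [8,9] concern temperatures above the BCS scale. Reflection positivity gives long-range order in special lattice models with Dirac points [10,11]. We know of no earlier derivation of the BCS phase from a delta interaction between spin-½ electrons with a Fermi surface.

We do not prove spontaneous symmetry breaking at fixed $k_F$, which would require $h\to0$ before $k_F\to\infty$. Nor do we treat $g\to0$ at fixed $k_F$, since the field in (7) is small compared with the gap only if $k_F$ exceeds a power of $1/\Delta$. The frequency cutoff of [1] is kept throughout, and the exponents are not optimized.

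The proof uses no expansion. The polynomial $f$ has a Lee–Yang property, which implies correlation inequalities. These reduce the error in the self-consistency equation to one local correlation. That correlation is bounded by the $L^4$ norm of a wave with momenta in the shell, which is small because the Fermi surface is curved.

Several ingredients have predecessors.

- A Lee–Yang theorem for the attractive Hubbard model was proved in [12]. Our Lemma 1 is a matrix version, obtained from [13,14] in the manner of [15].
- Lemma 2(i) strengthens the Rayleigh inequality for stable polynomials [16]. The lower bound in (8) is related to the capacity inequalities of [17].
- The martingale in Lemma 5 is Eldan's stochastic localization [18].
- Lemma 4 is a restriction estimate of Zygmund's type [19]. Such estimates were combined with variance bounds for the Anderson model in [20].

## II. Proof of Theorems

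Constants $C,c>0$ depend only on $d$, $\nu$ and upper bounds for $g$ and $h$, unless stated otherwise. We assume that $k_F$ is large in terms of these, and put $\varepsilon=k_F^{-1/10}$.

The density of states in the shell is $N_0(1+2e/k_F)^{(d-2)/2}$. We choose $L_0(k_F)$ so large that for $L\ge L_0$ and all $F\in C^1[-1,1]$

$$\Big|L^{-d}\sum_{|e_{\bf k}|\le1}F(e_{\bf k})-N_0\int_{-1}^1F\Big|\le\frac{CN_0}{k_F}\big(\|F\|_\infty+\|F'\|_\infty\big),\tag9$$

and so large that the lattice point counts in Lemma 4 are bounded by a constant times the corresponding volumes.

Let $u_z\in\mathbb C^M$ have entries $\kappa^{-1/2}e^{-ikz}$. Then $\int u_zu_z^*\,dz=1$ and $\rho:=|u_z|^2=|M|/\kappa\le CN_0$. Put

$$x_z=(u_z,0),\qquad y_z=(0,u_z),\qquad X_z=x_zy_z^*+y_zx_z^*,$$

and let $U_z$ be the matrix with the two columns $x_z,y_z$.

A product of two or four fields is a trigonometric polynomial of bounded degree. Its integral therefore equals its Riemann sum over a sufficiently fine grid. We fix such a grid, with cell volume $w$, and from now on $\int dz$ means $w\sum_z$.

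Write $\partial_X$ for the derivative in the direction of a matrix $X$, and $\partial_v=\partial_{vv^*}$ for a vector $v$. One has

$$(\bar\Psi x_zx_z^*\Psi)(\bar\Psi y_zy_z^*\Psi)=-n_\uparrow n_\downarrow,\qquad\bar\Psi X_z\Psi=n_\uparrow+n_\downarrow,\qquad n_\sigma^2=0.$$

Hence

$$f(A)=\prod_z\big(1-\lambda w\,\partial_{x_z}\partial_{y_z}\big)\det A=\mathbb E\det(A+\xi),\qquad\xi=\int s_zX_z\,dz,\tag{10}$$

where the $s_z$ are independent real centered Gaussian variables of variance $\lambda/w$.

**Lemma 1:** *If ${\rm Im}\,A:=(A-A^*)/2i$ is positive definite, then $f(A)\ne0$.*

**Proof:** Call a polynomial stable if it has no zero at which all variables have positive imaginary part. For $r\ge0$, the operator $1-r\partial_1\partial_2$ maps a stable polynomial to a stable polynomial or to zero [13,14]. By Hurwitz' theorem, so does setting a variable equal to zero. The polynomial

$$\det\Big({\rm Re}A+\zeta\,{\rm Im}A+\sum_z(t_zx_zx_z^*+t_z'y_zy_z^*)\Big)$$

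is stable in $(\zeta,t,t')$. Apply the operators in (10) and set $t=t'=0$. The result has leading coefficient $\det{\rm Im}A\neq0$ in $\zeta$, so it does not vanish at $\zeta=i$. ∎

Now let $A$ be Hermitian with $f(A)\ne0$. For Hermitian $X$ and vectors $u,v$ define

$$\mathcal L(X)=-\partial_X\Gamma,\qquad\mathcal D(X)=\mathcal L(X)-\Gamma X\Gamma,$$

$$\ell(u,v)=\langle u,\mathcal L(vv^*)u\rangle,\qquad\delta(u,v)=\langle u,\mathcal D(vv^*)u\rangle.$$

Both $\ell=-\partial_u\partial_v\log f$ and $\delta$ are symmetric in $u,v$. For $\lambda=0$ one has $\delta=0$.

**Lemma 2:** *(i) $\delta(u,v)\ge0$ and $\delta(u,u)=0$. Thus $\mathcal D$ and $\mathcal L$ map positive matrices to positive matrices.*

*(ii) For all $u,v$ and $z$,*

$$|\langle u,\mathcal L(X_z)v\rangle|\le\sqrt{\ell(u,x_z)\ell(v,y_z)}+\sqrt{\ell(u,y_z)\ell(v,x_z)},\tag{11}$$

*and the same holds with $\mathcal D,\delta$ in place of $\mathcal L,\ell$.*

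**Proof:** (i) Let $W$ have columns $u,v$. Put $G=W^*\Gamma W$ and $\gamma=\partial_u\partial_vf/f$. Then

$$\delta(u,v)=\det G-\gamma.\tag{12}$$

Both terms vanish for $u=v$. By (10), for every $2\times2$ matrix $N$,

$$f(A+WNW^*)/f(A)=1+{\rm tr}(GN)+\gamma\det N.$$

By Lemma 1 and Hurwitz' theorem this is nonzero when ${\rm Im}N>0$. For $N=(-ir-G)^{-1}$ with $r>0$, the right side equals $(-r^2-\delta)\det N$. So the real number $\delta$ is not negative.

(ii) For $r>0$ we have $\pm X_z\le Y:=r\,x_zx_z^*+r^{-1}y_zy_z^*$. Hence $\pm\mathcal L(X_z)\le\mathcal L(Y)$, which gives

$$|\langle u,\mathcal L(X_z)v\rangle|^2\le\big(r\ell(u,x_z)+r^{-1}\ell(u,y_z)\big)\big(r\ell(v,x_z)+r^{-1}\ell(v,y_z)\big).$$

The infimum over $r$ is the square of the right side of (11). The argument for $\mathcal D$ is identical. ∎

For $h>0$, let $\mathcal A_h$ be the set of Hermitian matrices

$$A=\begin{pmatrix}P&B\\B^*&-Q\end{pmatrix},\qquad P\ge h,\quad Q\ge h,$$

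with $B$ arbitrary. This set contains $A_h$ and is invariant under adding $\xi$.

**Lemma 3:** *Let $A\in\mathcal A_h$. Then $\|A^{-1}\|\le1/h$, $f(A)\ne0$, and*

$$\|\Gamma\|\le h^{-1},\qquad\mathcal L(1)\le h^{-2}.\tag{13}$$

*The upper diagonal block of $\Gamma$ is positive and the lower one is negative.*

**Proof:** Let $\sigma={\rm diag}(1,-1)$. Then ${\rm Re}\langle\sigma v,Av\rangle\ge h|v|^2$, so $\|A^{-1}\|\le1/h$. By Schur complements, $\det A$ has the sign $(-1)^{|M|}$, and the diagonal blocks of $A^{-1}$ are positive and negative respectively. The same is true of $A+\xi$. By (10), $f(A)\neq0$ and $\Gamma$ is an average of $(A+\xi)^{-1}$ with respect to a probability measure. This proves everything except the last bound in (13).

The matrix $S=e^{\theta\sigma}$ satisfies $S\xi S=\xi$ and $\det S=1$. Hence $f(SAS)=f(A)$ and $\Gamma(SAS)=S^{-1}\Gamma(A)S^{-1}$. Differentiation at $\theta=0$ gives the Ward identity

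$$\mathcal L\big({\rm diag}(P,Q)\big)=\tfrac12(\sigma\Gamma+\Gamma\sigma).$$

The left side is at least $h\mathcal L(1)$ by Lemma 2, and the right side is at most $1/h$. ∎

**Lemma 4:** *If $\psi\in\mathbb C^M$ is a unit vector and $\psi(z)=\langle u_z,\psi\rangle$, then $\int|\psi(z)|^4dz\le CN_0\varepsilon^2$.*

**Proof:** The integral equals $\kappa^{-1}\sum_q|c_q|^2$, where $c_q=\sum_k\psi_k\psi_{q-k}$. Put $R=k_F^{2/5}$.

There are at most $C\kappa R^d$ values of $q$ with $|{\bf q}|\le R$ and $c_q\neq0$, and each has $|c_q|\le1$. They contribute at most $CR^d\le CN_0\varepsilon^2$, because $d\ge2$.

Let $|{\bf q}|>R$. If $k$ and $q-k$ lie in $M$, then $|e_{\bf k}-e_{{\bf q}-{\bf k}}|\le2$. This confines $\bf k$ to a slab of thickness $4k_F/R$. A slab of thickness $t$ contains at most a fraction $C(t/r)^{1/2}$ of a sphere of radius $r$. So the sum defining $c_q$ has at most $C\kappa N_0R^{-1/2}$ terms, and

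$$|c_q|^2\le C\kappa N_0\varepsilon^2\sum_k|\psi_k|^2|\psi_{q-k}|^2.$$

Summation over $q$ completes the proof. ∎

The next lemma is the main estimate. It says that the interacting state obeys Wick's rule at coinciding points, up to an error which is small compared with the natural size $N_0^2$.

**Lemma 5:** *For $A\in\mathcal A_h$ and every $z$,*

$$0\le\delta(x_z,y_z)\le CN_0^2\varepsilon^2h^{-4}.\tag{14}$$

**Proof:** Let $s_z(t)$, $0\le t\le1$, be independent Brownian motions of variance $t\lambda/w$, and let $\xi_t=\int s_z(t)X_z\,dz$. Let $f_t$ be the polynomial (10) with coupling $(1-t)\lambda$. Denote by $\Gamma_t,\mathcal L_t,\ell_t$ the quantities formed from $f_t$ at the point $A+\xi_t\in\mathcal A_h$. Lemmas 2 and 3 apply to them for every path.

The process $f_t(A+\xi_t)$ is a martingale, and so are its derivatives in $A$. Change the measure by the positive density $\det(A+\xi_1)/f(A)$. Under the new measure,

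$$\Gamma_t\qquad\text{and}\qquad\gamma_t=\frac{\partial_{x_z}\partial_{y_z}f_t}{f_t}(A+\xi_t)$$

are martingales, and they are bounded by (12) and (13). By Girsanov's theorem,

$$d\Gamma_t=-\int\mathcal L_t(X_{z'})\,d\tilde s_{z'}(t)\,dz',$$

where the $\tilde s_{z'}$ are independent Brownian motions of variance $t\lambda/w$.

By (12), $\det(U_z^*\Gamma_tU_z)-\gamma_t$ equals $\delta(x_z,y_z)$ at $t=0$. It vanishes at $t=1$, since $f_1=\det$. A $2\times2$ determinant is a quadratic form, so Itô's formula gives

$$\delta(x_z,y_z)=-\lambda\,\mathbb E\int_0^1\!\!\int\det\big(U_z^*\mathcal L_t(X_{z'})U_z\big)\,dz'\,dt.\tag{15}$$

Bound each entry of this determinant by (11) and use the inequality of arithmetic and geometric means. This gives

$$\big|\det\big(U_z^*\mathcal L_t(X_{z'})U_z\big)\big|\le2\sum_{u\in\{x_z,y_z\}}\big(\ell_t(u,x_{z'})^2+\ell_t(u,y_{z'})^2\big).$$

The matrix $\mathcal L_t(uu^*)$ is positive, and its trace is $\langle u,\mathcal L_t(1)u\rangle\le\rho h^{-2}$. Diagonalizing its upper diagonal block, we can write

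$$\ell_t(u,x_{z'})=\sum_jp_j|\psi_j(z')|^2,\qquad p_j\ge0,\quad\sum_jp_j\le\rho h^{-2},$$

with unit vectors $\psi_j\in\mathbb C^M$. The triangle inequality in $L^2(dz')$ and Lemma 4 give

$$\int\ell_t(u,x_{z'})^2\,dz'\le C\rho^2h^{-4}N_0\varepsilon^2,$$

and likewise for $y_{z'}$. Insert this in (15) and use $\lambda N_0=g$ and $\rho\le CN_0$. ∎

For a $2\times2$ matrix $G$ write ${\rm adj}\,G={\rm tr}\,G-G$. The Hartree–Fock–Bogoliubov self-energy is expressed through the map

$$\mathcal SY=\int U_z\,{\rm adj}(U_z^*YU_z)\,U_z^*\,dz.\tag{16}$$

It preserves positivity, and $\|\mathcal SY\|\le\rho\|Y\|$ for Hermitian $Y$. The following proposition says that $\Gamma$ nearly solves the Bogoliubov–de Gennes self-consistency equation. Translation invariance is not assumed.

**Proposition:** *Let $A\in\mathcal A_h$ and $\tilde A=A-\lambda\mathcal S\Gamma$. Then $\tilde A\in\mathcal A_h$ and*

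$$\|\Gamma-\tilde A^{-1}\|\le C\varepsilon h^{-4}.\tag{17}$$

**Proof:** The signs in Lemma 3 show that $\tilde A\in\mathcal A_h$. We have $f\Gamma=\mathbb E[\det(A+\xi)\,(A+\xi)^{-1}]$. Multiply inside the expectation by $A+\xi$ and integrate by parts in $s_z$. This gives

$$f=Af\Gamma+\lambda\int X_z\,\partial_{X_z}(f\Gamma)\,dz,$$

that is,

$$1=A\Gamma+\lambda\int X_z\big({\rm tr}(X_z\Gamma)-\Gamma X_z\big)\Gamma\,dz-\mathcal E,\qquad\mathcal E=\lambda\int X_z\mathcal D(X_z)\,dz.$$

A computation with $2\times2$ matrices shows that

$$X_z\big({\rm tr}(X_z\Gamma)-\Gamma X_z\big)=-U_z\,{\rm adj}(U_z^*\Gamma U_z)\,U_z^*.$$

Hence $\tilde A\Gamma=1+\mathcal E$.

For a unit vector $v$, Lemma 2 and $\delta(y_z,y_z)=0$ give

$$|\langle y_z,\mathcal D(X_z)v\rangle|^2\le\delta(x_z,y_z)\,\delta(v,y_z),$$

and the same holds with $x_z$ and $y_z$ exchanged. Since $\int u_zu_z^*dz=1$, we have $|\int c_zu_z\,dz|^2\le\int|c_z|^2dz$ for any function $c_z$. Therefore

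$$|\mathcal Ev|^2\le\lambda^2\max_z\delta(x_z,y_z)\int\big(\delta(v,x_z)+\delta(v,y_z)\big)dz.$$

The integral is at most $\langle v,\mathcal L(1)v\rangle\le h^{-2}$. By (14), $\|\mathcal E\|\le C\varepsilon h^{-3}$. Finally, $\|\tilde A^{-1}\|\le1/h$. ∎

**Theorem 1:** *Let $d\ge2$, $L\ge L_0(k_F)$ and $h\ge k_F^{-1/400}$. Then, at $A=A_h$,*

$$\max_k\|\Gamma(k)-\Gamma^0(k)\|\le C\varepsilon h^{-11},\qquad|\lambda m-(\Delta_h-h)|\le C\varepsilon h^{-9}.\tag{18}$$

*In particular (7) holds. At fixed $\beta$, $\lambda m\to\Delta$ if $k_F\to\infty$ and $h\to0$ within this range.*

**Proof:** By translation invariance, $U_z^*\Gamma U_z=\kappa^{-1}\sum_k\Gamma(k)$ does not depend on $z$. This matrix is real, because $A_h$, $x_z$ and $y_z$ are invariant under complex conjugation combined with $k\to-k$. Its trace vanishes, as one sees by differentiating $f(SA_hS)=f(A_h)$. Since $\partial_h\log f={\rm tr}(\Gamma\sigma)$,

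$$U_z^*\Gamma U_z=\begin{pmatrix}m&n\\n&-m\end{pmatrix},\qquad m>0,\quad n\in\mathbb R.\tag{19}$$

Put $\Phi=h+\lambda m$ and $\tau=\lambda n$. Then

$$\tilde A(k)=\begin{pmatrix}\Phi&a_k+\tau\\ \bar a_k+\tau&-\Phi\end{pmatrix},\qquad\tilde A(k)^{-1}=\frac{\tilde A(k)}{E^2},\qquad E^2=k_0^2+(e_{\bf k}-\tau)^2+\Phi^2.$$

Let $\eta=\varepsilon h^{-4}$, and note that $\eta\ll h$. Summing (17) over $k$ and using (9), we obtain

$$\Phi-h=g\Phi\,I[E^{-2}]+O(\eta),\qquad\tau=g\,I[(\tau-e)E^{-2}]+O(\eta).\tag{20}$$

Since $E\ge\Phi$, the first equation implies $\Phi\le C$. Multiply it by $\tau/\Phi$ and subtract it from the second:

$$\frac{\tau h}\Phi+g\,I[eE^{-2}]=O\Big(\eta+\frac{\eta|\tau|}\Phi\Big).$$

Pairing $e$ with $-e$ shows that $I[eE^{-2}]$ has the sign of $\tau$. Hence $h|\tau|\le C\eta(\Phi+|\tau|)$, and so $|\tau|\le C\eta/h$.

Since $|\partial_\tau E^{-2}|\le2h^{-3}$, the first equation in (20) becomes

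$$\frac h\Phi+g\,b(\Phi)=1+O(\eta h^{-4}).$$

The left side is a function of $\Phi$ with derivative at most $-h/\Phi^2$. Both $\Phi$ and $\Delta_h$ are bounded by $C$, so comparison with (6) gives $|\Phi-\Delta_h|\le C\eta h^{-5}$. This is the second bound in (18).

The resolvent identity now gives

$$\|\tilde A^{-1}-\Gamma^0\|\le h^{-2}\big(|\tau|+|\Phi-\Delta_h|\big)\le C\varepsilon h^{-11}.\tag{21}$$

Together with (17), this proves the first bound. ∎

We turn to zero field. As in [1], let $\varepsilon_{\rm int}=\kappa^{-1}\partial_\lambda\log Z$ be the expectation of the interaction per unit volume. Let $\chi=\lim_{h\to0}m/h$ be the pair susceptibility.

**Theorem 2:** *(i) For all $\lambda,\beta,L$ and $k_F$, one has $Z\ge e^{-V_{\min}}$.*

*(ii) For $d\ge2$ and $L\ge L_0(k_F)$, with constants that may also depend on $g$,*

$$\log Z\le-V_{\min}+C\kappa N_0k_F^{-1/400},\qquad\lambda\chi\ge\Delta\,k_F^{1/400}-C.\tag{22}$$

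*(iii) At fixed $g$ and $\beta$, $\lambda^2\varepsilon_{\rm int}\to\Delta^2$ as $k_F\to\infty$ with $L\ge L_0(k_F)$.*

**Proof:** By (10), (12) and (19), for $h>0$,

$$\kappa^{-1}\partial_\lambda\log Z_h=m^2+n^2+\delta,\qquad\kappa^{-1}\partial_h\log Z_h=2m,$$

where $\delta=\delta(x_z,y_z)$. Given $\Phi>h\ge0$, put $m_*=(\Phi-h)/\lambda$. Integrate these derivatives along the path $\lambda_t=t\lambda$, $h_t=\Phi-t(\Phi-h)$, which starts at a free system. This gives the identity

$$\log Z_h=\sum_k\log\Big(1+\frac{\Phi^2}{|a_k|^2}\Big)-\kappa\lambda m_*^2+\kappa\lambda\int_0^1\big[(m_t-m_*)^2+n_t^2+\delta_t\big]dt.\tag{23}$$

For $h=0$ the endpoint is reached by continuity.

(i) Take $h=0$ in (23). The integral is nonnegative by Lemma 2, so $\log Z\ge-V_{\rm BCS}(\Phi)$ for every $\Phi>0$.

(ii) Take $h=k_F^{-1/400}$ and $\Phi=\Delta_h$. Then $h\le h_t\le C$, and the gap equation with coupling $tg$ and field $h_t$ has the solution $\Delta_h$ for every $t$. Theorem 1 and (9) show that $m_t-m_*$ and $n_t$ are $O(N_0k_F^{-1/20})$, uniformly in $t$. By (14), $\delta_t\le CN_0^2k_F^{-1/10}$. Therefore (23) gives

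$$\log Z_h\le-V_{\rm BCS}(\Delta_h)+\frac{2\kappa h\Delta_h}\lambda+C\kappa N_0k_F^{-1/10}\le-V_{\min}+C\kappa N_0h.$$

Let $D_s={\rm diag}(a_k)+\int s_zu_zu_z^*\,dz$. By (10),

$$Z_h=\mathbb E\det(h^2+D_s^*D_s)\Big/\prod_k|a_k|^2.\tag{24}$$

Hence $Z\le Z_h$, which proves the first bound in (22).

As a polynomial in $h^2$, $Z_h$ equals $f(A_0+\zeta)/\det A_0$ at $h^2=-\zeta^2$. By Lemma 1 and complex conjugation, this vanishes only for real $\zeta$. Thus $Z_h=Z\prod_j(1+h^2/\zeta_j^2)$ with real $\zeta_j$, and

$$\frac mh=\frac1\kappa\sum_j\frac1{\zeta_j^2+h^2}$$

decreases in $h$. So $\chi\ge m/h$ at $h=k_F^{-1/400}$. The second bound in (22) follows from (18) and $\Delta_h\ge\Delta$.

(iii) The determinant $\det D_s$ is affine in each $s_z$. By (24), $Z$ is therefore a polynomial in $\lambda$ with nonnegative coefficients, and $\log Z$ is convex in $\log g$. By (i), (ii) and (9),

$$\frac{\log Z}{\kappa N_0}\longrightarrow\max_{\Phi\ge0}\Big\{I\Big[\log\Big(1+\frac{\Phi^2}{k_0^2+e^2}\Big)\Big]-\frac{\Phi^2}g\Big\}.$$

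The expression in braces is strictly concave in $\Phi^2$ and is maximal at $\Phi=\Delta$. The limit is thus differentiable in $\log g$, with derivative $\Delta^2/g$. Derivatives of convex functions converge wherever the limit is differentiable. Hence $\lambda\varepsilon_{\rm int}/N_0\to\Delta^2/g$. ∎

## III. The Fluctuations around the BCS Configuration

The map $\mathcal L$ gives the response of the two-point functions to a perturbation $X$ of the quadratic part of the action. Its matrix elements are the connected four-point functions. The random phase approximation [3] replaces $\mathcal L(X)$ by the sum of ladder and bubble diagrams built from the BCS propagator,

$$\mathcal L^{\rm RPA}(X)=\sum_{j\ge0}\mathcal K^j(\Gamma^0X\Gamma^0),\qquad\mathcal KY=\lambda\,\Gamma^0(\mathcal SY)\Gamma^0.\tag{25}$$

**Theorem 3:** *Let $d\ge2$, $L\ge L_0(k_F)$ and $k_F^{-1/400}\le h\le1$. Then the series (25) converges, and at $A=A_h$, for every Hermitian $X$,*

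$$\|\mathcal L(X)-\mathcal L^{\rm RPA}(X)\|\le Ck_F^{-1/40}\|X\|.\tag{26}$$

**Proof:** By linearity we may assume $0\le X\le1$. Write $\Gamma(t)=\Gamma(A_h+tX)$.

We first bound the Taylor remainder of $\Gamma(t)$. For a unit vector $v$ put $\varphi(t)=\langle v,\Gamma(t)v\rangle$, so that

$$f(A_h+tX+r\,vv^*)=f(A_h+tX)\big(1+r\varphi(t)\big).$$

By Lemma 1 and Hurwitz' theorem, the left side does not vanish if ${\rm Im}\,t>0$ and ${\rm Im}\,r>0$. So $\varphi$ is a real rational function with ${\rm Im}\,\varphi\le0$ in the upper half plane. It has the form

$$\varphi(t)=c_0-c_1t+\sum_j\frac{p_j}{t-t_j},\qquad c_1\ge0,\quad p_j>0,\quad t_j\in\mathbb R.$$

For real $|t|<h$ the matrix $A_h+tX$ lies in $\mathcal A_{h-|t|}$, so $|t_j|\ge h$ by Lemma 3. Also $\sum_jp_jt_j^{-2}\le|\varphi'(0)|\le h^{-2}$. Therefore

$$\Gamma(t)=\Gamma(0)-t\mathcal L(X)+O(t^2h^{-3}),\qquad0\le t\le h/2,\tag{27}$$

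in operator norm.

Apply the Proposition to $A_h+tX\in\mathcal A_{h/2}$. It gives $\Gamma(t)=\tilde A(t)^{-1}+O(\varepsilon h^{-4})$, where $\tilde A(t)=A_h+tX-\lambda\mathcal S\Gamma(t)$. By (27),

$$\tilde A(t)=\tilde A(0)+tY+O(t^2h^{-3}),\qquad Y=X+\lambda\mathcal S\mathcal L(X),\qquad\|Y\|\le Ch^{-2}.$$

Expand the inverse to first order and compare with (27):

$$\mathcal L(X)=\tilde A(0)^{-1}Y\tilde A(0)^{-1}+O\big(th^{-7}+\varepsilon h^{-4}/t\big).$$

Choose $t=\sqrt\varepsilon$ and use (21). Since $\varepsilon h^{-14}\le\sqrt\varepsilon\,h^{-7}$, we get

$$(1-\mathcal K)\mathcal L(X)=\Gamma^0X\Gamma^0+O(\sqrt\varepsilon\,h^{-7}).\tag{28}$$

It remains to invert $1-\mathcal K$. Put $E_k^2=|a_k|^2+\Delta_h^2$. Then $\Gamma^0(k)^2=E_k^{-2}$ times the unit matrix, so $c\le(\Gamma^0)^2\le h^{-2}$. By (9) and the gap equation,

$$\frac\lambda\kappa\sum_kE_k^{-2}=1-\frac h{\Delta_h}+O(k_F^{-1}h^{-3})\le1-ch.\tag{29}$$

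Hence $\mathcal K\big((\Gamma^0)^2\big)\le(1-ch)(\Gamma^0)^2$.

The map $\mathcal K$ preserves positivity, and a Hermitian matrix of norm $r$ lies between $\pm Cr(\Gamma^0)^2$. So $\sum_j\mathcal K^j$ converges, with norm at most $Ch^{-3}$ on Hermitian matrices. Applied to (28), this bounds the error by $C\sqrt\varepsilon\,h^{-10}\le Ck_F^{-1/40}$. ∎

To exhibit the Goldstone mode, let $q=(0,{\bf q})$. Let $X^{(q)}$ be multiplication by $\cos({\bf q}\cdot{\bf z})$ on both components, compressed to the momenta in $M$. It adds the term $\cos({\bf q}\cdot{\bf z})(\bar\psi_\uparrow\bar\psi_\downarrow-\psi_\downarrow\psi_\uparrow)$ to the action, which is a static field in the direction of the phase. The corresponding susceptibility is $\chi_\perp({\bf q})=\langle x_0,\mathcal L(X^{(q)})x_0\rangle$.

**Corollary:** *Under the assumptions of Theorem 3,*

$$\lambda\chi_\perp({\bf q})=\frac{\lambda\Pi_q}{1-\lambda\Pi_q}+O(k_F^{-1/40}),\qquad\Pi_q=\frac1\kappa\sum_{k,\,k+q\in M}\frac{k_0^2+e_{\bf k}e_{{\bf k}+{\bf q}}+\Delta_h^2}{E_k^2E_{k+q}^2},\tag{30}$$

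*and*

$$1-\lambda\Pi_q=\frac h{\Delta_h}+\frac\lambda{2\kappa}\sum_{k,\,k+q\in M}\frac{(e_{\bf k}-e_{{\bf k}+{\bf q}})^2}{E_k^2E_{k+q}^2}+\frac\lambda\kappa\sum_{k\in M,\;k+q\notin M}\frac1{E_k^2}+O(k_F^{-1}h^{-3}).\tag{31}$$

**Proof:** The matrix $A_{\Delta_h}(k+q)A_{\Delta_h}(k)$ is the numerator in (30) times the unit matrix, plus terms proportional to $e_{{\bf k}+{\bf q}}-e_{\bf k}$. The substitution ${\bf k}\to-{\bf k}-{\bf q}$ shows that these terms cancel in the sum over $k$. Hence

$$U_z^*\Gamma^0X^{(q)}\Gamma^0U_z=\Pi_q\cos({\bf q}\cdot{\bf z})\,Id.$$

So $\Gamma^0X^{(q)}\Gamma^0$ is an eigenvector of $\mathcal K$ with eigenvalue $\lambda\Pi_q$, and (30) follows from (26) and $\lambda|x_0|^2\le C$. For (31), write the numerator in (30) as $\frac12\big(E_k^2+E_{k+q}^2-(e_{\bf k}-e_{{\bf k}+{\bf q}})^2\big)$ and use (29). ∎

The second term in (31) is the coefficient $\alpha_q$ of [1] at $q_0=0$. The third comes from the sharp edge of the shell. Both vanish at ${\bf q}=0$, and below the BCS temperature $h/\Delta_h\to0$ as $h\to0$. The susceptibility (30) therefore has the Goldstone pole predicted by the quadratic form of the effective potential.
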